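# How many random points fill a polyhedron

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the number $N$ of independent uniform points of a $d$-dimensional convex body whose convex hull is expected to take up a given share of the volume. For a polytope with $n$ facets, we prove that $N\le(\gamma\ln(en/d))^{d/2}$, where $\gamma$ depends only on the share, and that the exponent $1/2$ cannot be improved. In particular, exponentially many points suffice for all polytopes with $n$ facets if and only if $n=O(d)$. We also answer the question of whether the threshold in $N$ is always sharp: it is sharp whenever it is superexponential, but not in general.

## 1. Introduction

Let us pick $N$ independent uniform points in a convex body $K\subset\mathbb R^d$ of large dimension. How large should $N$ be for their convex hull to hold most of the volume of $K$? Dyer, Füredi and McDiarmid [D+92] proved that for the cube the answer is about $(2.14)^d$. The transition is sharp: with a slightly smaller base the hull holds almost nothing, and with a slightly larger base almost everything. For the Euclidean ball, the transition occurs at $N=d^{(1+o(1))d/2}$, see [Pi07] and [B+19], and by a theorem of Groemer [Gr74] no body needs more points than the ball. Two general questions grew out of these results.

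The first is which polytopes behave like the cube. Frieze, Pegden and Tkocz [F+20] proved that exponentially many points suffice for the simplex, and hence for simplicial polytopes with exponentially many facets. The reduction to the simplex needs a triangulation of exponential size, which even the cube does not have. For a general polytope with $n$ facets, we know of no earlier bound better than the one for the ball, even when $n=O(d)$.

The second is whether the transition is always sharp. Brazitikos, Giannopoulos and Pafis [B+23] proved that it is sharp provided the standard deviation of the Cramér transform is small compared to its mean, and left the general case open. Sharp thresholds are known for many product measures [GG09] and rotationally invariant measures [BC24]. For moments of the Cramér transform, see [GT25].

In this paper, we answer both questions. Every polytope with $n$ facets is filled by $(\gamma\ln(en/d))^{d/2}$ random points, and the exponent is optimal. For every convex body, the transition takes place in a window of width $O(d)$ in $\ln N$. For a cube with two curved facets, both the width and the location of the window are of order $d$, so the transition is not sharp.

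Our main tool comes from the volume estimate of Barvinok and Rudelson [BR24], which builds on [BH10]. There, the volume of a polyhedron is expressed through the entropy of a maximum entropy distribution and the value of a log-concave density at its mean. That value is then shown to be within an exponential factor of its Gaussian counterpart. In [BR24], this is done at a single point, the analytic center, in order to find the volume. We do it at every point of the body, with the volume known, and obtain the Jacobian of the map that sends Lagrange multipliers to means. This produces the exponent $1/2$. The number of facets enters through a partial barycentric subdivision.

## 2. The main results and some applications

**(2.1) The setup.** Let $K\subset\mathbb R^d$ be a convex body and let $K_N$ be the convex hull of $N$ independent uniform points of $K$. For $0<\delta<1$, we define
$$v(K,N)=\frac{\mathbf E\operatorname{vol}K_N}{\operatorname{vol}K}\qquad\text{and}\qquad N(K,\delta)=\min\{N:\ v(K,N)\ge\delta\}.$$
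A sequence of bodies $K$ with $d\to\infty$ has a *sharp threshold* if $\ln N(K,1-\delta)/\ln N(K,\delta)\to1$ for every $0<\delta<1/2$.

Let $X$ be a uniform point of $K$. For $\theta\in\mathbb R^d$ and $x\in\operatorname{int}K$, let
$$\Lambda(\theta)=\ln\mathbf E\,e^{\langle\theta,X\rangle},\qquad \Phi(x)=\sup_\theta\bigl(\langle\theta,x\rangle-\Lambda(\theta)\bigr),\qquad T(K)=\mathbf E\,\Phi(X).\tag{2.1.1}$$
The function $\Phi$, called the *Cramér transform*, is convex and non-negative, and it vanishes only at the centroid. The numbers $N(K,\delta)$ and $T(K)$ are affine invariants. Unless stated otherwise, the constants in $O(\cdot)$ are absolute.

**(2.2) Theorem.** *For any $0<\delta<1$ there is $\gamma=\gamma(\delta)>0$ such that the following holds for all $n>d\ge1$, with $L=\ln(en/d)$.*

1. *Every $d$-dimensional polytope $P$ with at most $n$ facets satisfies*
$$N(P,\delta)\le\bigl(\gamma\min\{d,\,L\}\bigr)^{d/2}.$$
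2. *Some $d$-dimensional polytope $P$ with at most $n$ facets satisfies*
$$N(P,\delta)\ge\left(\frac1\gamma\min\left\{d,\,\frac{L}{\ln(eL)}\right\}\right)^{d/2}.$$

Thus exponentially many points suffice for all polytopes with $n=n(d)$ facets exactly when $n=O(d)$. If $n/d\to\infty$, $d\to\infty$ and $n\le e^d$, the largest value of $\ln N(P,\delta)$ is $(1/2+o(1))\,d\ln\ln(n/d)$. The two bounds differ by a factor of order $(\ln L)^{d/2}$, and we do not know which is closer to the truth at that level of precision.

**(2.3) Theorem.**

1. *There is an absolute constant $\gamma>0$ such that for every convex body $K\subset\mathbb R^d$ and every $0<\delta\le1/2$,*
$$T(K)-\gamma d\ln\frac1\delta\ \le\ \ln N(K,\delta)\ \le\ \ln N(K,1-\delta)\ \le\ T(K)+\gamma d\ln\frac1\delta.$$
2. *Let*
$$K=\left\{(y,\tau)\in[-1,1]^{d-1}\times\mathbb R:\ |\tau|\le1+200\left(\frac13-\frac{\|y\|^2}{d-1}\right)\right\}.$$
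*Then for every $0<\delta<1$ and all sufficiently large $d$,*
$$1.9\ \le\ \frac{\ln N(K,\delta)}d-\frac12\ln\frac1{1-\delta}\ \le\ 2.5.$$

By Part (1), the threshold is sharp whenever $\ln N(K,1/2)/d\to\infty$. The bodies of Part (2) are symmetric about all coordinate hyperplanes, and for large $d$ they satisfy
$$\ln N(K,0.1)\le2.56\,d\qquad\text{and}\qquad\ln N(K,0.9)\ge3.05\,d.$$
Hence they have no sharp threshold. They also show that the window in Part (1) has the right order in both $d$ and $\delta$.

**(2.4) Example: transportation and order polytopes.** The polytope of non-negative $k\times l$ matrices with prescribed positive row and column sums, $k,l\ge2$, has dimension $d=(k-1)(l-1)$ and at most $kl\le4d$ facets. Hence $e^{O(kl)}$ random matrices fill 99% of its volume, whatever the margins are. The order polytope of a poset on $d\ge2$ elements has $O(d^2)$ facets, so $(O(\ln d))^{d/2}$ points suffice there.

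**(2.5) Example: few vertices carry the volume.** Every point of $P$ lies in the convex hull of $d+1$ vertices. Hence, by Theorem 2.2, some $(O(L))^{d/2}$ vertices of $P$ span 99% of its volume. The total number of vertices can be as large as $(2n/d)^{d/2}$, as products of polygons show.

Section 3 contains the facts about maximum entropy densities that we need. In Section 4, we prove Part (1) of Theorem 2.3, which reduces Theorem 2.2 to estimating $T(P)$. The upper and lower bounds are proved in Sections 5 and 6. Section 7 treats Part (2) of Theorem 2.3.

## 3. Preliminaries

**(3.1) The maximum entropy density.** For $\theta\in\mathbb R^d$, we consider the log-concave density
$$p_\theta(y)=\frac{e^{\langle\theta,y\rangle-\Lambda(\theta)}}{\operatorname{vol}K}\qquad\text{for }y\in K.$$
Its mean is $\nabla\Lambda(\theta)$ and its covariance matrix is $\nabla^2\Lambda(\theta)$. The map $\nabla\Lambda$ is a diffeomorphism of $\mathbb R^d$ onto $\operatorname{int}K$, and its inverse is $x\mapsto\theta(x)=\nabla\Phi(x)$, see [Kl06] and [BE19]. For $\theta=\theta(x)$, we have $\Phi(x)=\langle\theta,x\rangle-\Lambda(\theta)$, that is,
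$$p_{\theta(x)}(x)=\frac{e^{\Phi(x)}}{\operatorname{vol}K}.\tag{3.1.1}$$

Let $Y$ be a random point of $K$ with mean $x$ and differential entropy $H(Y)$. Then $H(Y)\le-\mathbf E\ln p_{\theta(x)}(Y)$, with equality if $Y$ has density $p_{\theta(x)}$. Therefore,
$$\Phi(x)=\ln\operatorname{vol}K-\max\{H(Y):\ Y\in K,\ \mathbf EY=x\}.\tag{3.1.2}$$
Replacing $Y$ by $rY+(1-r)y$, we obtain
$$\Phi(rx+(1-r)y)\le\Phi(x)+d\ln\frac1r\qquad\text{for }y\in K\text{ and }0<r\le1.\tag{3.1.3}$$

Let $h(\theta)=\max_{y\in K}\langle\theta,y\rangle$, attained at $y_0$. The function
$$t\longmapsto t^d\int_Ke^{t(\langle\theta,y\rangle-h(\theta))}\,dy=\int_{t(K-y_0)}e^{\langle\theta,y\rangle}\,dy$$
is non-decreasing. Differentiating at $t=1$, we get the well-known inequality
$$h(\theta)-\langle\theta,\nabla\Lambda(\theta)\rangle\le d.\tag{3.1.4}$$

**(3.2) Results that we quote.** Let $Y\in\mathbb R^d$ have a log-concave density $p$.

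(a) There is an absolute constant $\kappa>1$ such that
$$\kappa^{-d}\le p(\mathbf EY)\sqrt{\det\operatorname{Cov}Y}\le\kappa^d.$$
The lower bound follows from Theorem 5.2 of [BR24]. The upper bound is the solution of the slicing problem by Klartag and Lehec [KL25], in its equivalent form for log-concave densities.

(b) A closed halfspace containing $\mathbf EY$ contains $Y$ with probability at least $1/e$. This is Grünbaum's inequality, see [LV07].

(c) The variance of $\ln p(Y)$ is at most $d$, see [F+16].

We need two more results.

(d) If $\pi$ is the orthogonal projection onto an $i$-dimensional subspace, then for every $u$,
$$\operatorname{vol}_i(\pi K)\cdot\operatorname{vol}_{d-i}\bigl(K\cap\pi^{-1}(u)\bigr)\le\binom di\operatorname{vol}K,$$
see [RS58].

(e) Suppose that every closed halfspace containing $x$ contains a random vector $X\in\mathbb R^d$ with probability at least $\alpha>0$. Then for some $N_0\le(3d+1)/\alpha$, the convex hull of $N_0$ independent copies of $X$ contains $x$ with probability at least $1/2$, see [H+23].

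Combining (3.1.1) with (a), we get the estimate on which Section 5 rests.

**(3.3) Lemma.** *Suppose that $\operatorname{vol}K=1$ and let $g(\theta)=\Phi(\nabla\Lambda(\theta))$. Then*
$$\kappa^{-2d}e^{-2g(\theta)}\le\det\nabla^2\Lambda(\theta)\le\kappa^{2d}e^{-2g(\theta)}\qquad\text{for all }\theta\in\mathbb R^d.\qquad\square$$

The next lemma relates random convex hulls to $\Phi$. It is essentially contained in [D+92] and [B+23], and we include a short proof.

**(3.4) Lemma.** *Let $G(t)=\Pr\{\Phi(X)\le t\}$. For all $N$ and $s\ge0$,*
$$G(\ln N-5\sqrt d-s)-e^{-s}\ \le\ v(K,N)\ \le\ G(\ln N+s)+e^{-s}.$$

*Proof.* The number $v(K,N)$ is the average of $\Pr\{x\in K_N\}$ over $x\in K$. Fix $x\in\operatorname{int}K$ and let $\theta=\theta(x)$. If $x\in K_N$, then one of the $N$ points lies in the set $\{y:\langle\theta,y-x\rangle\ge0\}$. By the Markov inequality, this set has probability at most $e^{-\Phi(x)}$. Hence $\Pr\{x\in K_N\}\le Ne^{-\Phi(x)}$, and the upper bound follows.

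Let $Y$ have density $p_\theta$ and let $S$ be a closed halfspace containing $x$. By (b) and (c), we have $\Pr\{Y\in S\}\ge1/e$ and $\mathbf E\langle\theta,Y-x\rangle^2\le d$. The Jensen and Cauchy–Schwarz inequalities give
$$\Pr\{X\in S\}=e^{-\Phi(x)}\,\mathbf E\left(\mathbf 1_S(Y)e^{-\langle\theta,Y-x\rangle}\right)\ge e^{-\Phi(x)-1-\sqrt{ed}}.$$
We have $1+\sqrt{ed}+\ln(3d+1)\le5\sqrt d$. So if $\Phi(x)\le\ln N-5\sqrt d-s$, the sample contains $\lfloor e^s\rfloor$ disjoint groups of the size $N_0$ given by (e). Then $\Pr\{x\notin K_N\}\le2^{-\lfloor e^s\rfloor}\le e^{-s}$. $\square$

## 4. Proof of Part (1) of Theorem 2.3

**(4.1) Lemma.** *We have $T(K)<\infty$ and $G(T(K))\ge1/e$. Moreover,*
$$G(t+du)\ge G(t)^{e^{-u}}\qquad\text{for }t>0\text{ and }u\ge0.\tag{4.1.1}$$

*Proof.* The sets $B_t=\{x:\Phi(x)\le t\}$ are convex. By (3.1.3), the set $B_{t+du}$ contains $e^{-u}B_t+(1-e^{-u})K$. Hence (4.1.1) follows from the Brunn–Minkowski inequality. In particular, $1-G(t)$ decays exponentially and $T(K)<\infty$.

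Since $\Phi$ is convex, the Brunn–Minkowski inequality also shows that $\ln G$ is concave. We have $\Pr\{G(\Phi(X))\le u\}\le u$ for all $u>0$, so $\mathbf E\ln G(\Phi(X))\ge-1$. By the Jensen inequality, $\ln G(T(K))\ge-1$. $\square$

**(4.2) Proof of Part (1).** Let $T=T(K)$ and $s=\ln(2/\delta)>1$. By Lemma 4.1, we have $G(T+ds)\ge1-e^{-s}$. Lemma 3.4 then gives
$$\ln N(K,1-\delta)\le T+(d+1)s+5\sqrt d+1.$$

Now let $t=\ln N(K,\delta)+s$. By Lemma 3.4, we have $G(t)\ge\delta/2=e^{-s}$. Hence $1-G(t+du)\le se^{-u}$ by (4.1.1), and
$$T\le t+d\int_0^\infty\min\{1,se^{-u}\}\,du=\ln N(K,\delta)+s+d(1+\ln s).$$
Both bounds follow. $\square$

## 5. Proof of the upper bound

In this section, we assume that all bodies have volume 1.

The first lemma shows that for a random point with a bounded density, one may replace the term $d\ln(1/r)$ in (3.1.3) by about half of it. The change of variables $x=\nabla\Lambda(\theta)$ was used by Klartag [Kl06] in the slicing problem. A related halving of the exponent, obtained by pairing a body with its polar, appears in [A+24].

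**(5.1) Lemma.** *Let $X'=\rho W+(1-\rho)Z$, where $W\in\operatorname{int}K$, $Z\in K$ and $\rho\in(0,1]$ are random, with any joint distribution. Suppose that $X'$ has a density bounded by $2^d$. Then*
$$\mathbf E\,\Phi(X')\le\mathbf E\,\Phi(W)+\frac{d+1}2\,\mathbf E\ln\frac1\rho+O(d).$$

*Proof.* Since $\int\det\nabla^2\Lambda(\theta)\,d\theta=\operatorname{vol}K=1$, Lemma 3.3 gives $\int e^{-2g(\theta)}\,d\theta\le\kappa^{2d}$. We substitute $x=\nabla\Lambda(\theta)$ and use the other half of Lemma 3.3. For every $r>0$, we obtain
$$\int_Ke^{2\Phi(x)-2g(r\theta(x))}\,dx\le\kappa^{2d}\int_{\mathbb R^d}e^{-2g(r\theta)}\,d\theta\le\kappa^{4d}r^{-d}.\tag{5.1.1}$$

Let $\theta=\theta(X')$ and let $r$ be the largest of the numbers $1,\frac12,\frac14,\ldots$ that does not exceed $\rho$. By (3.1.4),
$$r\bigl(h(\theta)-\langle\theta,W\rangle\bigr)\le h(\theta)-\langle\theta,X'\rangle\le d.$$
Since $\Lambda(r\theta)\ge\langle r\theta,W\rangle-\Phi(W)$, it follows that
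$$g(r\theta)\le rh(\theta)-\Lambda(r\theta)\le\Phi(W)+d.$$
We multiply (5.1.1) by $r^{d+1}$ and sum over all possible values of $r$. This gives
$$\mathbf E\left(r^{d+1}e^{2\Phi(X')-2\Phi(W)-2d}\right)\le2^d\kappa^{4d}\sum_{l\ge0}2^{-l}=2^{d+1}\kappa^{4d}.$$
It remains to apply the Jensen inequality and the bound $r\ge\rho/2$. $\square$

From now on, $P$ is a polytope with $n$ facets and centroid $c$. Let $a_j$ be the unit outer normal of the $j$-th facet, and let $\ell_j(x)$ be the distance from $x\in P$ to the hyperplane of that facet. We set
$$\eta=\frac{d^2}{2n^2}<\frac12.$$
Next, we show that shrinking $P$ by the factor $1-\eta$ costs little.

**(5.2) Lemma.** *If $X$ is uniform in $P$ and $X'=(1-\eta)X+\eta c$, then $T(P)\le\mathbf E\,\Phi(X')+2d$.*

*Proof.* A log-concave density $f$ on $[0,\infty)$ satisfies
$$f(0+)\int_0^\infty tf(t)\,dt\le1.\tag{5.2.1}$$
Indeed, if $a=f(0+)>0$, then $f(t)-ae^{-at}$ changes sign at most once, from positive to negative. So the mean of $f$ is at most $1/a$.

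Let $x\in\operatorname{int}P$ and $\theta=\theta(x)$. By the divergence theorem,
$$\theta=\int_P\nabla p_\theta=\sum_{j=1}^nw_ja_j,$$
where $w_j$ is the integral of $p_\theta$ over the $j$-th facet. If $Y$ has density $p_\theta$, then $\ell_j(Y)$ has a log-concave density with mean $\ell_j(x)$ and with value $w_j$ at $0+$. Hence $0\le w_j\le1/\ell_j(x)$. Integrating $\nabla\Phi=\theta$ along a segment, we get
$$\Phi(x)-\Phi(x')\le\sum_{j=1}^n\max\left\{0,\ \ln\frac{\ell_j(x')}{\ell_j(x)}\right\}\qquad\text{for }x,x'\in\operatorname{int}P.\tag{5.2.2}$$

The random variable $\xi_j=\ell_j(X)/\ell_j(c)$ has mean 1 and a log-concave density $f$ on $[0,\infty)$. We apply (5.2.1) to $\xi_j-t$ conditioned on $\xi_j>t$, and get $f(t+)\,\mathbf E\max\{0,\xi_j-t\}\le1$. Thus $f\le2$ almost everywhere on $[0,1/2]$. Therefore $\Pr\{\xi_j\le t\}\le2t$ for all $t>0$, and $\mathbf E\,\xi_j^{-1/2}\le2\sqrt2$. By (5.2.2) and the inequality $\ln(1+t)\le\sqrt t$,
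$$T(P)-\mathbf E\,\Phi(X')\le\sum_{j=1}^n\mathbf E\ln\left(1+\frac\eta{\xi_j}\right)\le2\sqrt2\,n\sqrt\eta=2d.\qquad\square$$

**(5.3) The barycentric subdivision.** For a face $F$ of $P$, let $c_F$ be its centroid. A *flag* is a chain of faces $P=F_0\supset F_1\supset\dots\supset F_d$, where $F_i$ has codimension $i$. We write $c_i=c_{F_i}$. The simplices $\operatorname{conv}(c_0,\dots,c_d)$, one for each flag, triangulate $P$. In a fixed dimension and for $N\to\infty$, flags are known to govern the volume of $P\setminus P_N$, see [BB93].

A uniform point $X\in P$ almost surely determines a flag and a representation
$$X=\sum_{i=0}^d\lambda_ic_i.\tag{5.3.1}$$
Given the flag, the vector $(\lambda_0,\dots,\lambda_d)$ is uniform on the standard simplex. Hence it is independent of the flag. For a face $F$ of codimension $i$, let $p_F=\Pr\{F_i=F\}$.

**(5.4) Lemma.** *For a face $F$ of codimension $i<d$, we have*
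$$\Phi\bigl((1-\eta)c_F+\eta c\bigr)\le\ln\frac1{p_F}+i\ln\frac1\eta+d\ln4+1.$$

*Proof.* The case $i=0$ is trivial, so let $i\ge1$. Let $\pi$ be the orthogonal projection along the affine hull of $F$ onto an $i$-dimensional subspace. First, we prove that
$$p_F\le\operatorname{vol}_{d-i}(F)\operatorname{vol}_i(\pi P).\tag{5.4.1}$$
Let $x$ lie in the interior of a simplex of the subdivision with $F_i=F$. Then
$$x=\sum_{q<i}\lambda_qc_q+\Bigl(1-\sum_{q<i}\lambda_q\Bigr)y\qquad\text{for some }y\in F.$$
We claim that $\pi(x)$ determines $F_q$ and $\lambda_q$ for all $q<i$.

Let $I$ be the set of indices of the facets containing $F$. For $j\in I$, the number $\ell_j(x)=\sum_{q<i}\lambda_q\ell_j(c_q)$ depends only on $\pi(x)$. Moreover, $\ell_j(c_q)=0$ exactly when the $j$-th facet contains $F_q$. Suppose that $F_0,\dots,F_q$ and $\lambda_0,\dots,\lambda_{q-1}$ have been found, where $q<i$. For $j\in I$ with $\ell_j(c_q)>0$, we have
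$$\frac{\ell_j(x)-\sum_{l<q}\lambda_l\ell_j(c_l)}{\ell_j(c_q)}\ge\lambda_q,$$
with equality exactly when the $j$-th facet contains $F_{q+1}$. Such a facet exists, and its intersection with $F_q$ is $F_{q+1}$. Hence $\lambda_q$ and $F_{q+1}$ are determined, and the claim follows by induction. Thus the points $x$ under consideration that have a given projection lie in a single translate of $tF$ for some $t\le1$. This proves (5.4.1).

Now let $z=(1-\eta)c_F+\eta c$, fix $\theta\in\mathbb R^d$, and let $P^+=\{y\in P:\langle\theta,y-c\rangle\ge0\}$. By (b), we have $\operatorname{vol}P^+\ge1/e$. By (d), every fiber of $\pi$ in $P$ has volume at most $2^d/\operatorname{vol}_i(\pi P)$. Hence
$$\operatorname{vol}_i(\pi P^+)\ge\frac{\operatorname{vol}_i(\pi P)}{e\,2^d}.$$

For each $y\in P^+$, the polytope $P$ contains the set $(1-\eta)F+\eta y$. This set lies in one fiber of $\pi$ and has centroid $z+\eta(y-c)$. By the Jensen inequality, the integral of $e^{\langle\theta,x-z\rangle}$ over it is at least $2^{-d}\operatorname{vol}_{d-i}(F)$. The fibers that arise in this way lie over a translate of $\eta\,\pi P^+$. Integrating over them and using (5.4.1), we get
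$$e^{\Lambda(\theta)-\langle\theta,z\rangle}\ge2^{-d}\operatorname{vol}_{d-i}(F)\,\eta^i\operatorname{vol}_i(\pi P^+)\ge\frac{\eta^ip_F}{e\,4^d}.$$
Since $\theta$ is arbitrary, the lemma follows from (2.1.1). $\square$

**(5.5) Proof of Part (1) of Theorem 2.2.** We may assume that $P$ has exactly $n$ facets. Let $k=\lceil d/L\rceil$, so that $1\le k\le d$. In the notation of (5.3.1), we define
$$\rho=\sum_{i<k}\lambda_i\qquad\text{and}\qquad W=\sum_{i<k}\frac{\lambda_i}\rho\bigl((1-\eta)c_i+\eta c\bigr).$$
Then $X'=(1-\eta)X+\eta c$ equals $\rho W+(1-\rho)Z$ for some $Z\in P$. The density of $X'$ is at most $(1-\eta)^{-d}\le2^d$. The random variable $\rho$ has the beta distribution with parameters $k$ and $d+1-k$, so
$$\mathbf E\ln\frac1\rho=\sum_{j=k}^d\frac1j\le1+\ln\frac dk\le1+\ln\min\{d,L\}.\tag{5.5.1}$$

Let $1\le i<k$, so that $i<d/L$. A face of codimension $i$ is the intersection of some $i$ facets, so there are at most $\binom ni$ such faces. Bounding the entropy of $F_i$ by the logarithm of this number, we get
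$$\mathbf E\ln\frac1{p_{F_i}}\le i\ln\frac{en}i=iL+i\ln\frac di\le2d.$$
Also, $i\ln(1/\eta)\le2iL\le2d$. By Lemma 5.4,
$$\mathbf E\,\Phi\bigl((1-\eta)c_i+\eta c\bigr)\le7d\qquad\text{for all }0\le i<k.$$
Since $\Phi$ is convex and the weights $\lambda_i/\rho$ are independent of the flag, $\mathbf E\,\Phi(W)\le7d$. Lemmas 5.1 and 5.2, together with (5.5.1), now give
$$T(P)\le\frac d2\ln\min\{d,L\}+O(d).$$
Part (1) of Theorem 2.3 completes the proof. $\square$

## 6. Proof of the lower bound

We use the fact that a random vector $Y\in\mathbb R^k$ satisfies
$$H(Y)\le\frac k2\ln\left(\frac{2\pi e}k\,\mathbf E\|Y-\mathbf EY\|^2\right).\tag{6.0.1}$$

**(6.1) Lemma.** *For every $k\ge1$ there is a $k$-dimensional polytope $Q_k$ with at most $(3\sqrt k)^k$ facets and $T(Q_k)\ge\frac k2\ln\frac k{22}$.*

*Proof.* Let $U$ be a $k^{-1/2}$-net in the unit sphere of $\mathbb R^k$ with $|U|\le(3\sqrt k)^k$, and let
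$$Q_k=\{x:\ \langle u,x\rangle\le1\text{ for all }u\in U\}.$$
Then $Q_k$ contains the unit ball. Every $x\in Q_k$ satisfies $\|x\|(1-\frac1{2k})\le1$, so $Q_k$ lies in the ball of radius $R=1+1/k$.

The unit ball contains a cube of side $2/\sqrt k$, so $\operatorname{vol}Q_k\ge(4/k)^{k/2}$. A centered ball has the least second moment among bodies of a given volume. Hence a uniform point $X\in Q_k$ satisfies $\mathbf E\|X\|^2\ge k/(k+2)$, and $R^2-\mathbf E\|X\|^2\le5/k$.

A random point $Y\in Q_k$ with mean $x$ satisfies $\mathbf E\|Y-x\|^2\le R^2-\|x\|^2$. By (3.1.2), (6.0.1) and the Jensen inequality,
$$T(Q_k)\ge\frac k2\ln\frac4k-\frac k2\ln\frac{10\pi e}{k^2}\ge\frac k2\ln\frac k{22}.\qquad\square$$

**(6.2) Proof of Part (2) of Theorem 2.2.** If $L<e^3$, a simplex works as soon as $\gamma\ge e^3$. Otherwise, let $k=\min\{d,\lfloor L/\ln L\rfloor\}$. Then
$$k\ln(3\sqrt k)\le L\left(\frac{\ln3}3+\frac12\right)\le L-1.$$
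We write $d=k_1+\dots+k_a$ with $a=\lceil d/k\rceil$ and the summands as equal as possible, so that $k/4\le k_i\le k$. The polytope $P=Q_{k_1}\times\dots\times Q_{k_a}$ has at most $d\,e^{L-1}=n$ facets. By (2.1.1), the functional $T$ is additive under direct products, and hence
$$T(P)\ge\frac d2\ln\frac k{88}.$$
It remains to apply Part (1) of Theorem 2.3. $\square$

## 7. Proof of Part (2) of Theorem 2.3

Let $m=d-1$ and
$$\varphi(y)=1+200\left(\frac13-\frac{\|y\|^2}m\right).$$
The function $\varphi$ is concave, so $K$ is convex. For $x=(y,\tau)\in K$, let $\omega(x)=\varphi(y)-|\tau|$.

**(7.1) Lemma.** *Let $X$ be uniform in $K$ and let $d\to\infty$. Then $\omega(X)$ converges in distribution to the uniform distribution on $[0,1]$. With probability tending to 1,*
$$1.91\le\frac{\Phi(X)}d-\frac12\ln\frac1{\omega(X)}\le2.45.$$

*Proof.* Under the uniform measure on $[-1,1]^m$, the function $\varphi$ has mean 1 and variance $O(1/m)$. Hence $\operatorname{vol}K=2^{m+1}(1+o(1))$, and the $y$-component of $X$ is within $o(1)$ of the uniform distribution on the cube in total variation. Given $y$, the variable $\omega$ is uniform on $[0,\varphi(y)]$. The first assertion follows.

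It therefore suffices to consider points $x=(y,\tau)$ with $\omega_0\le\omega\le1.2$, where $\omega=\omega(x)$ and $\omega_0>0$ is an arbitrary fixed number. The $O(1)$ terms below may depend on $\omega_0$.

Let $(Y,V)$ be a random point of $K$ with mean $x$. Then
$$\frac{200}m\,\mathbf E\|Y-y\|^2=\varphi(y)-\mathbf E\,\varphi(Y)\le\varphi(y)-\mathbf E|V|\le\omega.$$
Since $V$ is bounded by an absolute constant, (3.1.2) and (6.0.1) give
$$\Phi(x)\ge\frac m2\ln\frac1\omega+\frac m2\ln\frac{400}{\pi e}-O(1).$$
As $\frac12\ln\frac{400}{\pi e}>1.92$, the lower bound follows.

For the upper bound, let $\sigma=\sqrt\omega/10\le0.11$ and $b_i=\min\{\sigma,\,1-|y_i|\}$. If $u$ is uniform in the box $\prod_i[-b_i,b_i]$, then $200\,\mathbf E\|u\|^2/m\le2\omega/3$. The variances of $\|u\|^2/m$ and $\langle y,u\rangle/m$ are $O(1/m)$. By the Chebyshev inequality, for large $m$ at least half of the box satisfies
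$$\frac{200}m\bigl(2|\langle y,u\rangle|+\|u\|^2\bigr)\le\frac{5\omega}6.\tag{7.1.1}$$

Let $M$ be the set of pairs $(u,t)$ such that $u$ lies in the box, $u$ satisfies (7.1.1), and $|t|\le\omega/6$. Then $M=-M$ and $x+M\subset K$. Applying (3.1.2) to the uniform distribution on $x+M$, we get
$$\Phi(x)\le\ln\frac{\operatorname{vol}K}{\operatorname{vol}M}\le\frac m2\ln\frac1\omega+m\ln10+\sum_{i=1}^m\max\left\{0,\ \ln\frac{0.11}{1-|y_i|}\right\}+O(1).$$
By the law of large numbers, the last sum divided by $m$ tends to $0.11$ in probability. Since $\ln10+0.11<2.42$, the upper bound follows. $\square$

**(7.2) Proof of Part (2).** Let $q=\frac12\ln\frac1{1-\delta}$. By Lemma 7.1, for every $t\ge0$ the probability that $\frac12\ln(1/\omega(X))\le t$ tends to $1-e^{-2t}$. This limit is strictly increasing in $t$ and equals $\delta$ at $t=q$. Applying Lemma 7.1 again, we obtain
$$\limsup_{d\to\infty}G\bigl((q+1.905)d\bigr)<\delta<\liminf_{d\to\infty}G\bigl((q+2.49)d\bigr).$$
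We apply Lemma 3.4 with $s=\sqrt d$. For large $d$, it gives $v(K,N)<\delta$ whenever $\ln N\le(q+1.9)d$, and $v(K,N)>\delta$ for $N=\lfloor e^{(q+2.5)d}\rfloor$. $\square$
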